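\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\ucd}{\underline{\mathrm{cd}}\,}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\hy}{\mathcal H}
\newcommand{\mR}{\mathcal R}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title[Undecidability for hyperbolic groups]{Undecidability of dimension, quasi-isometry and commensurability for hyperbolic groups}
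\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F67, 20F10; Secondary 20J06, 20F65}
\keywords{hyperbolic group, cohomological dimension, classifying space, quasi-isometry, commensurability, strict hyperbolisation, Rips construction}

\begin{abstract}
We show that every finitely presented module over the group ring of a finitely presented group is the top compactly supported cohomology of a $3$--dimensional $\CAT(-1)$ complex with a free cocompact group action. It follows that no algorithm computes the cohomological dimension of a torsion-free hyperbolic group. Using the same construction, we show that no algorithm decides whether two such groups are quasi-isometric, whether they are commensurable, or whether their boundaries are homeomorphic. We also determine how the dimension of a group with a finite classifying space can depend on the field of coefficients. For instance, a hyperbolic group can have dimension three over the rationals and dimension two over every finite field.
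\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a discrete group $G$ and a non-zero commutative ring $R$, the \emph{cohomological dimension} $\cd_RG$ is the projective dimension of the trivial $RG$--module $R$. We write $\cd G$ for $\cd_\Z G$. If $G$ is torsion-free, then $\cd G$ agrees with the Bredon cohomological dimension $\ucd G$, and unless it equals two it is the least dimension of a classifying space for $G$. If $G$ has a finite classifying space, then
\begin{equation}\label{eq:cd}
\cd_RG=\max\{k\mid H^k(G;RG)\neq0\},
\end{equation}
and $H^k(G;RG)$ is the compactly supported cohomology of the universal cover of that space \cite[VIII.6--7]{Bro}.

In several important cases, \eqref{eq:cd} reduces to a finite computation. Bestvina \cite{Bes} expressed the virtual cohomological dimension of a Coxeter group in terms of the cohomology of finitely many finite complexes. Degrijse and Mart\'{\i}nez-P\'erez \cite{DMP} obtained such a formula for the Bredon dimension of groups whose classifying space for proper actions has a compact strict fundamental domain. Petrosyan and Prytu{\l}a \cite{PP} simplified the formula, extended it to other coefficients and constructed the corresponding models of minimal dimension.

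It is natural to ask whether the minimal dimension can be found without a strict fundamental domain. The first class to consider is that of hyperbolic groups, where a cocompact model can be computed from a presentation. Here, by Bestvina and Mess \cite{BM}, we have
\begin{equation}\label{eq:BM}
H^{k+1}(G;RG)\cong\check H^{k}(\partial G;R)\quad\text{for }k\geqslant1,
\end{equation}
and $\dim\partial G=\cd G-1$ if $G$ is torsion-free. Epstein asked whether the groups in \eqref{eq:BM} can be computed by an algorithm (see \cite[\S1]{BesQ}). We show that one cannot even decide whether they vanish. The reason is that the top cohomology can be prescribed at will.

By a \emph{negatively curved complex} we mean a finite piecewise hyperbolic complex that is locally $\CAT(-1)$. A connected one is aspherical, and its fundamental group is torsion-free and hyperbolic.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intromain}
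Let $n\geqslant3$, let $Q$ be a finitely presented group and let $M$ be a finitely presented right $\Z Q$--module. Then there is a connected $n$--dimensional negatively curved complex with fundamental group $G$, and an epimorphism $G\to Q$, such that
\begin{enumerate}
\item $H^n(G;\Z G)\cong M$ as right $\Z G$--modules,
\item $\cd_RG=n$ if $M\otimes R\neq0$, and $\cd_RG=n-1$ otherwise.
\end{enumerate}
\end{theorem}

The construction is effective, and this has the following consequence.

\begin{theorem}[Theorem~\ref{thm:dim}]\label{thm:introdim}
Let $n\geqslant3$. No algorithm decides, given a finite presentation of a torsion-free hyperbolic group $G$ with $\cd G\in\{n-1,n\}$, whether $\cd G=n$.
\end{theorem}

Thus neither the minimal dimension of a classifying space nor the dimension of the boundary is computable. The bound $n\geqslant3$ is sharp.

The isomorphism problem for hyperbolic groups is solvable, by work of Sela \cite{Sel}, Dahmani--Groves \cite{DGr} and Dahmani--Guirardel \cite{DGu}. To the best of our knowledge, the analogous problems for commensurability and quasi-isometry have remained open. Using the rational cohomological dimension to tell groups apart, we settle both.

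\begin{theorem}[Theorem~\ref{thm:qi}]\label{thm:introqi}
None of the following can be decided by an algorithm, given finite presentations of two torsion-free hyperbolic groups of cohomological dimension at most three:
\begin{enumerate}
\item whether the groups are quasi-isometric,
\item whether their boundaries are homeomorphic,
\item whether they have isomorphic subgroups of finite index.
\end{enumerate}
\end{theorem}

Our last result concerns coefficients. Let $\Pi$ consist of $0$ and the primes, and put $\F_0=\Q$. Groups with $\cd_\Q G<\cd_{\F_p}G<\infty$ are well known \cite{BM,DL}. They come from Coxeter groups, where Bestvina's formula implies that the virtual dimension over $\F_p$ is at least the rational one, with equality for almost all $p$. Neither restriction holds in general.

\begin{theorem}[Theorem~\ref{thm:fields}]\label{thm:introfields}
Let $n\geqslant3$ and $\Omega\subseteq\Pi$. There is a torsion-free hyperbolic group $G$ with
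\[\cd_{\F_p}G=\begin{cases}n-1&\text{if }p\in\Omega,\\ n&\text{if }p\in\Pi\smallsetminus\Omega\end{cases}\]
if and only if $\Omega$ is recursively enumerable and is cofinite in case it contains $0$.
\end{theorem}

The proofs combine the strict hyperbolisation of Charney and Davis \cite{CD} with the construction of Rips \cite{Rip}, which is a familiar source of undecidable problems about subgroups of hyperbolic groups \cite{BMS}. We keep the curvature negative by never using the same corner twice, as in Wise's version of that construction \cite{Wis}. The fact that suitable quotients preserve cohomology in high degrees is also known, see Petrosyan--Sun \cite{PS} and, for a recent application, Fournier-Facio--Sauer \cite{FS}. The new point is to place the generators of the Rips kernel inside the top-dimensional strata of a hyperbolised complex. The kernel then acts trivially on the top cohomology, which becomes a module over the quotient group.

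Section~\ref{sec:hyp} collects what we need about hyperbolisation. We prove Theorem~\ref{thm:intromain} in Section~\ref{sec:rips} and Theorem~\ref{thm:introqi} in Section~\ref{sec:qi}. In Section~\ref{sec:app} we deduce Theorems~\ref{thm:introdim} and~\ref{thm:introfields}, and we show that the equality $\vcd G=\ucd G$ is undecidable as well.

\section{Strict hyperbolisation and marked complexes}\label{sec:hyp}

In this section we recall strict hyperbolisation and compute its top cohomology. We then show how to produce vertices at which many geodesic loops start in widely separated directions.

Fix $n\geqslant3$. All simplicial complexes are finite and of dimension at most $n$. Such a complex $K$ is \emph{pure} if it is a union of $n$--simplices. Its barycentric subdivision $K'$ has a folding map $K'\to\Delta^n$, which sends the barycentre of each $i$--simplex to the vertex $i$.

\begin{theorem}[{\cite[\S7]{CD}, see also \cite[\S2]{Bel}}]\label{thm:CD}
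There is a compact connected oriented $n$--manifold with corners $P$, triangulated by hyperbolic simplices, and a map $P\to\Delta^n$ with the following properties. The preimage of each $i$--face is a non-empty, possibly disconnected, $i$--dimensional face of $P$, and it is a point if $i=0$. For a simplicial complex $K$, let $\hy(K)=K'\times_{\Delta^n}P$ and let $\varphi\colon\hy(K)\to K$ be the projection. Then
\begin{enumerate}
\item $\hy(K)$ is negatively curved, and $\hy(L)$ is locally convex in $\hy(K)$ for every subcomplex $L\subseteq K$,
\item if $K$ is a PL manifold then $\hy(K)$ is a manifold with boundary $\hy(\partial K)$, and it is orientable if $K$ is,
\item $\varphi$ is surjective on integral homology.
\end{enumerate}
\end{theorem}

Thus each $n$--simplex of $K'$ is replaced by a copy of $P$, which we call a \emph{block}. If $K$ is pure and connected then $\hy(K)$ is connected. We regard the vertices of $K$ as vertices of $\hy(K)$.

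\begin{lemma}\label{lem:top}
If $K$ is pure and $\mathcal A$ is a local system on $K$, then $H^n(\hy(K);\varphi^*\mathcal A)\cong H^n(K;\mathcal A)$, naturally in $\mathcal A$.
\end{lemma}

\begin{proof}
Both groups are cokernels of the last cellular coboundary map. Orient the $n$--simplices of $K'$ by the folding map, and the blocks as copies of $P$. The system $\varphi^*\mathcal A$ is constant on each block. Since $P$ is connected and oriented, the relations given by the $(n-1)$--cells inside the blocks leave one copy of the coefficient group for each $n$--simplex of $K'$.

Every other $(n-1)$--cell lies over an $(n-1)$--simplex $\tau$ of $K'$, and every $\tau$ occurs. The blocks that contain this cell correspond to the $n$--simplices that contain $\tau$. They are glued by the identity of a single face of $P$, so their incidence numbers with the cell are all equal. The same is true of the incidence numbers at $\tau$ in $K'$. Hence the cell imposes exactly the same relations as $\tau$.
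\end{proof}

A \emph{geodesic loop} at $v$ is a local geodesic that starts and ends at $v$. It determines two points of the link of $v$, which we call its \emph{directions}. Links carry the length metric, which is not truncated at $\pi$.

\begin{definition}\label{def:marked}
An \emph{$r$--marking} of a negatively curved complex $X$ consists of distinct \emph{special vertices} $v_1,\dots,v_q$ and, for each $j$, geodesic loops $\ell_{j,1},\dots,\ell_{j,r}$ at $v_j$, all of the same positive length, such that
\begin{enumerate}
\item no loop meets a special vertex except at its endpoints,
\item for $i\neq i'$, the directions of $\ell_{j,i}$ are at distance at least $2\pi$ in $\Lk(v_j,X)$ from those of $\ell_{j,i'}$.
\end{enumerate}
\end{definition}

The next two lemmas provide markings.

\begin{lemma}\label{lem:loops}
There are constants $\lambda,D>0$, depending only on $n$, with the following property. Let $v$ be a vertex of $K$. For every edge $\tau$ of $\Lk(v,K)$ there is a geodesic loop $\ell_\tau$ at $v$ of length $\lambda$ that lies in $\hy(v*\tau)$ and meets $v$ only at its endpoints. If $\tau$ and $\tau'$ are at distance at least $D$ in the $1$--skeleton of $\Lk(v,K)$, then the directions of $\ell_\tau$ are at distance at least $2\pi$ from those of $\ell_{\tau'}$.
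\end{lemma}

\begin{proof}
The hyperbolisation of an edge is an arc together with possibly some circles. Hence the three vertices of $\Delta^2$ lie on one boundary circle of the surface $\hy(\Delta^2)$. The component containing this circle is not a disc, for otherwise the negatively curved surface $\hy(\partial\Delta^3)$ would have a spherical component. Choose a shortest essential loop in $\hy(\Delta^2)$ based at a vertex of $\Delta^2$. It is a geodesic loop, and by minimality it meets its base point only at its endpoints. Let $\ell_\tau$ be a copy of it in $\hy(v*\tau)$. By local convexity this is a geodesic loop in $\hy(K)$.

Let $x_0\in P$ be the point over the vertex $0$. The projection $\hy(K)\to P$ induces a length-preserving map $\Lk(v,\hy(K))\to\Lk(x_0,P)$. The faces of $P$ opposite to the vertices $1,\dots,n$ determine closed subsets of $\Lk(x_0,P)$ with empty intersection. So there is $\delta>0$ such that every path of length at most $\delta$ in $\Lk(x_0,P)$ misses one of them. It follows that every such path in $\Lk(v,\hy(K))$ lies over the open star of a single vertex of $\Lk(v,K')$. A path of length less than $2\pi$ therefore lies over a chain of at most $2\pi/\delta+1$ overlapping open stars. Since $\Lk(v,K')$ is isomorphic to the barycentric subdivision of $\Lk(v,K)$, this gives the constant $D$.
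\end{proof}

\begin{lemma}\label{lem:subdiv}
Let $v$ be a vertex of a pure complex $K$ and let $h\geqslant0$. One can subdivide $K$ so that the link of $v$, in $K$ and in each subcomplex containing $v$, is replaced by its $h$--th barycentric subdivision. Only simplices of dimension at least two that contain $v$ are subdivided. The number of $n$--simplices increases by at most twice the number of $(n-1)$--simplices of the new link.
\end{lemma}

\begin{proof}
Let $\tau$ be a simplex of dimension $d\geqslant1$ in the link of $v$. Stellar subdivision of $v*\tau$ changes the link by the stellar subdivision of $\tau$. If $\tau$ lies in $k$ top simplices of the link, then the link gains $dk$ top simplices and the complex gains $(d+1)k\leqslant2dk$. Iterated barycentric subdivision of the link is a sequence of such moves.
\end{proof}

\section{A Rips construction and the top cohomology}\label{sec:rips}

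In this section we show that a marking allows one to impose Rips relations while keeping the curvature negative. We then prove Theorem~\ref{thm:main}.

Let $X$ be a connected $r$--marked complex. Choose a finite set $S$, and a set of vertices of $X$ that contains the special ones. Form $X^+$ from $X$ by adding a vertex $o$, a loop at $o$ for every $s\in S$, and an edge $e_y$ from $o$ to every chosen vertex $y$. All new edges have length one. For a path $c$ in $X$ between chosen vertices $y$ and $y'$, put $\hat c=e_y\,c\,e_{y'}^{-1}$. Let
\[A_j=\langle\hat\ell_{j,1},\dots,\hat\ell_{j,r}\rangle\leqslant\pi_1(X^+,o).\]
We use the same notation for the image of $A_j$ in a quotient group.

\begin{definition}
A loop at $o$ is \emph{admissible} if it has the form $w$ or $w\,\hat c\,w'$. Here $w$ and $w'$ are non-empty reduced words in $S^{\pm1}$, and $c$ is a non-constant local geodesic in $X$ that meets special vertices at most at its endpoints.
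\end{definition}

\begin{proposition}\label{prop:rips}
For all $\lambda,T,C>0$ the following holds when $r$ is large enough. Let $X^+$ be as above, with marked loops of length $\lambda$. Suppose that we are given at most $Cr$ pairs $(t,j)$, where $t$ is an admissible loop of length at most $T$ and $1\leqslant j\leqslant q$. Then one can attach to $X^+$ one disc for each pair, along a loop of the form
\begin{equation}\label{eq:relator}
t\;e_{v_j}\,\ell_{j,i_0}\ell_{j,i_1}\cdots\ell_{j,i_m}\,e_{v_j}^{-1},
\end{equation}
so that the resulting complex $Y$ is negatively curved. In particular, $t\in A_j$ in $\pi_1(Y)$ for each pair $(t,j)$.
\end{proposition}

\begin{proof}
Put $L=T+2+2\lambda$. There are $\alpha,\beta>0$ such that every isosceles hyperbolic triangle with legs $L$ and base in $[\lambda,L]$ has apex angle at least $\alpha$ and base angles at least $\beta$. Choose integers $m\geqslant2\pi/\alpha$ and $g\geqslant\max\{3,\pi/\beta\}$.

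There are finite regular graphs of girth at least $g$ and arbitrarily large degree \cite{ES}. Taking disjoint copies of one of them and adding isolated vertices, we obtain for every large $r$ a graph $\Theta$ on $\{1,\dots,r\}$ with girth at least $g$ and more than $(C+1)mr$ edges. A graph with $r$ vertices and more than $mr$ edges has a subgraph of minimal degree greater than $m$, and hence an embedded path with $m$ edges. So we can choose, one after another, pairwise edge-disjoint paths $i_0,\dots,i_m$ in $\Theta$, one for each pair $(t,j)$. They define the loops \eqref{eq:relator}.

Call the $m$ junctions between $\ell_{j,i_{k-1}}$ and $\ell_{j,i_k}$ the \emph{corners} of \eqref{eq:relator}. They cut it into $m$ sides, with lengths in $[\lambda,L]$. On each side erect an isosceles hyperbolic triangle with legs $L$, and glue these triangles cyclically along their legs. The result is a disc with cone angle at least $m\alpha\geqslant2\pi$ at the centre. Its boundary angle is at least $2\beta$ at the corners and equals $\pi$ elsewhere. Attach this disc along \eqref{eq:relator}.

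After subdivision $Y$ is a piecewise hyperbolic complex, and we have to show that its links are $\CAT(1)$ \cite[Theorem~II.5.2]{BH}. This is clear in the interiors of the discs and of the new edges. The link of $o$ is a graph whose edges have length $\pi$. None of them is a loop, because \eqref{eq:relator} never backtracks at $o$. So this link is $\CAT(1)$.

Now let $y\in X$. The link $\Lk(y,Y)$ is obtained from $\Lambda=\Lk(y,X)$ by adding a point $*$ for the edge $e_y$, if there is one, and arcs of three kinds:
\begin{enumerate}
\item[(a)] arcs of length $\pi$ from $*$ to $\Lambda$,
\item[(b)] if $y$ is not special, arcs of length $\pi$ whose endpoints are at distance at least $\pi$ in $\Lambda$, which come from local geodesics passing through $y$,
\item[(c)] if $y=v_j$, an arc of length at least $2\beta$ for each corner at $y$.
\end{enumerate}
This space is locally $\CAT(1)$. By \cite[Theorem~II.5.4]{BH} it suffices to rule out an isometrically embedded circle of length less than $2\pi$. Such a circle cannot lie in $\Lambda$, so it contains an added arc. It cannot pass through $*$, as it would then contain two arcs of type (a). It cannot contain an arc of type (b), as it would then also contain a second such arc or a path in $\Lambda$ of length at least $\pi$.

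So $y=v_j$, and the circle alternates between arcs of type (c) and possibly constant paths in $\Lambda$. Each arc joins directions of $\ell_{j,i}$ and $\ell_{j,i'}$ for an edge $\{i,i'\}$ of $\Theta$, and distinct arcs give distinct edges. By Definition~\ref{def:marked}(2), each of the paths in $\Lambda$ joins directions of the same loop. Thus the edges form a closed trail in $\Theta$. There are at least $g$ of them, so the circle has length at least $2\beta g\geqslant2\pi$. This is a contradiction.
\end{proof}

\begin{remark}
The subcomplex $X$ is not locally convex in $Y$, since the arcs of type (c) create shortcuts in its links. This is essential: we need $\pi_1(X)\to\pi_1(Y)$ to have a kernel.
\end{remark}

We can now prove the realisation theorem.

\begin{theorem}\label{thm:main}
Let $n\geqslant3$, let $Q$ be a finitely presented group and let $M$ be a finitely presented right $\Z Q$--module. Then there is a connected $n$--dimensional negatively curved complex with fundamental group $G$, and an epimorphism $G\to Q$, such that
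\begin{enumerate}
\item $H^n(G;\Z G)\cong M$ as right $\Z G$--modules,
\item $\cd_RG=n$ if $M\otimes R\neq0$, and $\cd_RG=n-1$ otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1.} A finite complex that realises $M$.\smallskip

Let $M$ have generators $x_i$ and relations $\sum_ix_im_{ik}=0$. Take the wedge of a presentation complex for $Q$ with one $(n-1)$--sphere $\sigma_k$ for each relation. For each $i$ attach an $n$--cell with cellular boundary $\sum_km_{ik}\sigma_k$. Wedge on one more $(n-1)$--sphere. Replace the result by a homotopy equivalent simplicial complex of dimension at most $n$, and make it pure by gluing an $n$--simplex along each maximal simplex of smaller dimension. We obtain a pure complex $K_0$ with
\[\pi_1(K_0)=Q\quad\text{and}\quad H^n(K_0;\Z Q)\cong M,\]
and such that $H_{n-1}(K_0)$ surjects onto $\Z$.

Orient the edges of $K_0$ and choose a maximal tree. We use the presentation $Q=\langle S\mid\mR\rangle$ in which $S$ consists of the edges of $K_0$ and one more letter $z$. The relators are $z$, the edges of the tree and the boundaries of the triangles.\medskip

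\noindent\textbf{Step 2.} The marking.\smallskip

Let $\Sigma_1,\dots,\Sigma_q$ be the $n$--simplices of $K_0$. Subdivide each $\Sigma_j$ as a cone from its barycentre $v_j$. The mesh of iterated barycentric subdivisions tends to zero, so there is $h_0$ such that the $h_0$--th subdivision of $\Delta^{n-1}$ has an edge at combinatorial distance at least $D$ from the boundary. Apply Lemma~\ref{lem:subdiv} at every $v_j$ with $h+h_0$ subdivisions, and call the result $K$.

The $h$--th subdivision of the link of $v_j$ has $r=(n+1)(n!)^h$ top simplices. Choosing an edge deep inside each of them, we get $r$ edges of $\Lk(v_j,K)$ at pairwise distance at least $D$. By Lemma~\ref{lem:loops} they define an $r$--marking of $X=\hy(K)$ with special vertices $v_1,\dots,v_q$. The loops at $v_j$ lie in
\[W_j=\varphi^{-1}(\Sigma_j),\]
which is a compact connected orientable $n$--manifold containing no other special vertex. By Lemma~\ref{lem:subdiv}, the number of cells of $X$ is $O(r)$ as $h\to\infty$.\medskip

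\noindent\textbf{Step 3.} The group $G$.\smallskip

Form $X^+$ using $S$ and all vertices of $X$. For each vertex $y$ of $X$ choose a vertex $\kappa(y)$ of the smallest simplex of $K_0$ containing $\varphi(y)$. Extend $\varphi$ to $X^+\to K_0$ as follows. Send $o$ to a base vertex, and each $s\in S$ to a loop representing it. Send $e_y$ to the path in the tree that ends at $\kappa(y)$, followed by the segment from $\kappa(y)$ to $\varphi(y)$.

If $\varepsilon$ is an oriented edge of $X$ from $y$ to $y'$, then $\varphi(\varepsilon)$, $\kappa(y)$ and $\kappa(y')$ lie in a common simplex of $K_0$. Hence $\varphi_*(\hat\varepsilon)$ is represented by the word $s_\varepsilon$ given by the edge from $\kappa(y)$ to $\kappa(y')$. This word is empty if the two vertices coincide. Note also that $\varphi_*(A_j)=1$ for all $j$.

Consider the following pairs:
\begin{align}
&(\rho,1)&&\text{for }\rho\in\mR,\label{eq:r1}\\
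&(s\,\hat\ell_{1,i}\,s^{-1},1)&&\text{for }s\in S^{\pm1}\text{ and all }i,\label{eq:r2}\\
&(z\,\hat\varepsilon\,s_\varepsilon^{-1}z^{-1},1)&&\text{for all edges }\varepsilon\text{ of }X,\label{eq:r3}\\
&(z\,\hat\ell_{1,i}\,z^{-1},j)&&\text{for all }i\text{ and all }j\geqslant2.\label{eq:r4}
\end{align}
There are $O(r)$ of them, and the loops are admissible and of length bounded independently of $h$. So for large $h$, Proposition~\ref{prop:rips} yields a negatively curved complex $Y$. Let $G=\pi_1(Y,o)$. All attaching loops map trivially to $Q$, so $\varphi$ extends to $Y$ and induces an epimorphism $G\to Q$. Let $N$ be its kernel.

\begin{claim}
For every $j$ the image of $\pi_1(W_j)$ in $G$ is equal to $N$.
\end{claim}

The group $G$ is generated by $S$ and the loops $\hat\varepsilon$. By \eqref{eq:r2}, the elements of $S$ normalise $A_1$. Then \eqref{eq:r3} gives $\hat\varepsilon\in A_1s_\varepsilon$. Thus $A_1$ is normal, and $G/A_1$ is generated by $S$. By \eqref{eq:r1}, the relations $\mR$ hold in $G/A_1$. Since $A_1\leqslant N$, we conclude that $A_1=N$. Now \eqref{eq:r4} gives $N\leqslant A_j$ for all $j$. The image of $\pi_1(W_j)$ contains $A_j$, and it lies in $N$ because $\Sigma_j$ is contractible. This proves the claim.\medskip

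\noindent\textbf{Step 4.} The cohomology of $G$.\smallskip

The complex $Y$ is aspherical and is obtained from $X$ by adding cells of dimension at most two. Since $n\geqslant3$, we get $H^n(G;\Z G)\cong H^n(X;\Z G)$.

Let $X'$ be the preimage in $X$ of the $(n-1)$--skeleton of $K_0$. For a left $\Z G$--module $E$, Poincar\'e--Lefschetz duality and the claim give natural isomorphisms
\[H^n(X,X';E)\cong\bigoplus_jH^n(W_j,\partial W_j;E)\cong\bigoplus_jH_0(W_j;E)\cong\bigoplus_jE_N,\]
where $E_N$ denotes the coinvariants. This group surjects onto $H^n(X;E)$, as $\dim X'<n$. Let $I$ be the kernel of $\Z G\to\Z Q$. The map $I_N\to(\Z G)_N=\Z Q$ is zero. Hence so is the first map in the exact sequence of right $\Z G$--modules
\[H^n(X;I)\to H^n(X;\Z G)\to H^n(X;\Z Q)\to0.\]
By Lemma~\ref{lem:top} we obtain $H^n(G;\Z G)\cong H^n(K_0;\Z Q)\cong M$, which is (1).

Top cohomology is a cokernel, so $H^n(G;RG)\cong M\otimes R$. By Theorem~\ref{thm:CD}(3), the group $H_{n-1}(Y)$ surjects onto $H_{n-1}(K_0)$, and hence onto $\Z$. Thus $H^{n-1}(G;R)\neq0$ for every $R$. Now (2) follows from \eqref{eq:cd}.
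\end{proof}

\begin{remark}\label{rem:effective}
For fixed $n$ these constructions are algorithmic. The triangulated block $P$, an edge path homotopic to the loop of Lemma~\ref{lem:loops}, the constant $D$ and rational bounds for the relevant lengths form a fixed finite set of data. Suitable $T$, $C$, $m$ and $g$ can be computed from the input. The graph $\Theta$ and the paths in it are found by exhaustive search. The remaining steps are explicit, so we can compute the cell structure of $Y$ and a presentation of $G$.
\end{remark}

\section{Quasi-isometry and commensurability}\label{sec:qi}

In this section we attach the same discs to two locally isometric closed $3$--manifolds, exactly one of which is orientable. Either the discs kill an orientation-reversing loop, and the rational dimension drops, or the two complexes have a common cover. Throughout the section $n=3$.

\begin{proposition}\label{prop:pair}
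There is an algorithm which, given a finite presentation $Q=\langle S_0\mid\mR\rangle$ and a non-empty reduced word $w$ in $S_0^{\pm1}$, produces connected $3$--dimensional negatively curved complexes $Y_0$ and $Y_1$, with fundamental groups $G_0$ and $G_1$, such that
\begin{enumerate}
\item if $w=1$ in $Q$, then $\cd_\Q G_0=3$ and $\cd_\Q G_1\leqslant2$,
\item if $w\neq1$ in $Q$, then $Y_0$ and $Y_1$ have isometric universal covers,
\item if $w\neq1$ in some finite quotient of $Q$, then $Y_0$ and $Y_1$ have a common finite cover.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that the relators are non-empty and reduced. Put $S=S_0\sqcup\{z\}$.

Let $V$ be a triangulated solid torus in which $\partial V$ is a full subcomplex. This property persists under subdivision, and it ensures that the double $2V$ is a simplicial complex. Fix an embedded simplicial circle $c\subset\partial V$ that generates $\pi_1(V)$, and a vertex $v\in c$.

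Given $r$, subdivide $V$ at $v$ as in Lemma~\ref{lem:subdiv} until $\Lk(v,\partial V)$ has $r$ edges at pairwise distance at least $D$ in $\Lk(v,V)$. Since $2V$ folds onto $V$, the same bound holds in $\Lk(v,2V)$. Let $U=\hy(V)$, a compact connected orientable $3$--manifold. By Lemma~\ref{lem:loops}, its double $X_0=\hy(2V)$ has an $r$--marking with one special vertex $v$, whose loops $\ell_1,\dots,\ell_r$ lie in $\partial U$.

Let $\gamma\subset\partial U$ be the component of $\hy(c)$ through $v$. It is a geodesic loop at $v$, and its length does not depend on $r$ because $c$ has not been subdivided. The homomorphism $\theta=\varphi_*\colon\pi_1(U,v)\to\pi_1(V)=\Z$ satisfies
\[\theta(\gamma)=1\quad\text{and}\quad\theta(\ell_i)=0.\]

Let $U_0\to U$ be the trivial double cover, and let $U_1\to U$ be the double cover defined by $\theta$ modulo $2$. Then $X_0$ is obtained from $U_0$ by identifying the two points over each point of $\partial U$. Let $X_1$ be obtained from $U_1$ in the same way. It is a closed connected $3$--manifold containing $\partial U$. It is locally isometric to $X_0$, by isometries that restrict to the identity on $\partial U$. The manifold $X_0$ is orientable. In $X_1$, the two sides of the orientable surface $\partial U$ form the double cover $\partial U_1$. Therefore a loop in $\partial U$ reverses the orientation of $X_1$ exactly when $\theta$ is odd on it.

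Form $X_0^+$ using $S$ and the single vertex $v$. Write $A$ for $A_1$, and consider the admissible loops
\begin{equation}\label{eq:pairloops}
\rho\quad(\rho\in\mR),\qquad s\,\hat\ell_i\,s^{-1}\quad(s\in S^{\pm1},\ 1\leqslant i\leqslant r),\qquad wz\,\hat\gamma\,w^{-1}z^{-1}.
\end{equation}
There are $O(r)$ of them and their lengths are bounded. For large $r$, Proposition~\ref{prop:rips} gives a negatively curved complex $Y_0$. The added cells meet $X_0$ only in $\partial U$, so we can attach the same cells to $X_1$ and obtain a complex $Y_1$. It is locally isometric to $Y_0$, and hence negatively curved. In both $G_0$ and $G_1$, the elements \eqref{eq:pairloops} lie in $A$. The construction is algorithmic as in Remark~\ref{rem:effective}.\smallskip

(1). The subgroup $A\leqslant G_1$ is normalised by $S$ and contains $\mR$. If $w=1$ in $Q$, it follows that $w\in A$. The last loop in \eqref{eq:pairloops} then gives $\hat\gamma\in A$. So the product of $\gamma$ with some word in the loops $\ell_i$ is trivial in $G_1$. This product reverses the orientation of $X_1$. Let $\Q^{\mathrm{or}}$ be the orientation system of $X_1$. By Poincar\'e duality,
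\[H^3(G_1;\Q G_1)\cong H^3(X_1;\Q G_1)\cong H_0(X_1;\Q^{\mathrm{or}}\otimes\Q G_1).\]
The last group vanishes, because an element of $\pi_1(X_1)$ acts on the coefficients as $-1$. Thus $\cd_\Q G_1\leqslant2$. On the other hand $H^3(G_0;\Q)\cong H^3(X_0;\Q)\cong\Q$.\smallskip

(2) and (3). Let $Y$ be the complex obtained by attaching the same cells to $U$. There are folding maps $Y_k\to Y$ for $k=0,1$. Over the interior of $U$ they are the double covers $U_k\to U$, and elsewhere they are bijective.

Put $u=z^{-1}w^{-1}zw\in Q*\langle z\rangle$. Define a homomorphism $\pi_1(Y)\to Q*\langle z\rangle$ by sending each $s\in S$ to itself and each $x\in\pi_1(U,v)$ to $u^{\theta(x)}$. It is well defined, because it kills the loops $\hat\ell_i$ and all the loops \eqref{eq:pairloops}.

Suppose that $w\neq1$ in a quotient $\bar Q$ of $Q$. Map $Q*\langle z\rangle$ to the wreath product $(\Z/2)\wr\bar Q$, sending $z$ to the generator of one coordinate. The image of $u$ is the product of the generators of two different coordinates, so it has order two. Let $\bar Y\to Y$ be the regular cover defined by the composite $\pi_1(Y)\to(\Z/2)\wr\bar Q$, and let $\bar U$ be the preimage of $U$. Each component of $\bar U$ is isomorphic to $U_1$ as a cover of $U$. Hence both $U_0$ and $U_1$ pull back to the trivial double cover of $\bar U$.

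It follows that the covers $Y_k\times_Y\bar Y\to Y_k$ have isometric total spaces: each is obtained from $\bar Y$ by gluing a second copy of $\bar U$ along $\partial\bar U$. Taking $\bar Q=Q$ proves (2), and taking $\bar Q$ finite proves (3).
\end{proof}

For commensurability we need the following strong form of the unsolvability of the word problem, which comes from the work of Slobodskoi \cite{Slo} and Kharlampovich \cite{Kha}. See also the account in \cite[\S2]{BW}.

\begin{theorem}\label{thm:slob}
Consider pairs consisting of a finite presentation and a word $w$ in its generators. No recursive set contains all pairs in which $w$ is trivial in the group and omits all pairs in which $w$ is non-trivial in some finite quotient.
\end{theorem}

\begin{theorem}\label{thm:qi}
None of the following can be decided by an algorithm, given finite presentations of two torsion-free hyperbolic groups of cohomological dimension at most three:
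\begin{enumerate}
\item whether the groups are quasi-isometric,
\item whether their boundaries are homeomorphic,
\item whether they have isomorphic subgroups of finite index.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G_0$ and $G_1$ be given by Proposition~\ref{prop:pair}. If $w=1$, then \eqref{eq:cd} and \eqref{eq:BM} show that $\check H^2(\partial G_0;\Q)\neq0$ and $\check H^2(\partial G_1;\Q)=0$. So the boundaries are not homeomorphic, and the groups are neither quasi-isometric nor commensurable.

If $w\neq1$, then both groups act geometrically on the same space, so they are quasi-isometric and have homeomorphic boundaries. An algorithm for (1) or (2) would therefore solve the word problem in every finitely presented group, contrary to the Novikov--Boone theorem.

If $w\neq1$ in a finite quotient, then the groups have isomorphic subgroups of finite index. An algorithm for (3) would therefore contradict Theorem~\ref{thm:slob}.
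\end{proof}

\section{Applications and examples}\label{sec:app}

In this section we apply Theorem~\ref{thm:main} to particular modules.

\subsection{Undecidability of dimension}

\begin{theorem}\label{thm:dim}
Let $n\geqslant3$. No algorithm decides, given a finite presentation of a torsion-free hyperbolic group $G$ with $\cd G\in\{n-1,n\}$, whether $\cd G=n$.
\end{theorem}

\begin{proof}
Fix a finitely presented group $Q$ with unsolvable word problem. For a word $w$ let $M_w=\Z Q/(2-w)\Z Q$. As an abelian group, $M_w$ is a direct sum of copies of $\Z[\langle w\rangle]/(2-w)$. The latter is $\Z[1/2]$ if $w$ has infinite order, and $\Z/(2^k-1)$ if $w$ has order $k$. So $M_w=0$ if and only if $w=1$. By Theorem~\ref{thm:main} and Remark~\ref{rem:effective}, we can compute from $w$ a presentation of a torsion-free hyperbolic group $G_w$ with $\cd G_w=n-1$ if $w=1$, and $\cd G_w=n$ otherwise.
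\end{proof}

For $n=3$ the proof shows, by \eqref{eq:BM}, that one cannot decide whether $\check H^2(\partial G;\Z)=0$ or whether $\dim\partial G=1$. For $n\geqslant4$ it shows that the minimal dimension of a classifying space is not computable.

\begin{remark}
Theorem~\ref{thm:dim} fails for $n=2$. By Stallings' theorem, $\cd G\leqslant1$ if and only if $G$ is isomorphic to the free group of rank $b_1(G)$, and this can be decided by \cite{DGr}.
\end{remark}

\subsection{Groups with $\vcd G<\ucd G$}

Brown asked whether the virtual cohomological dimension is always attained by a classifying space for proper actions. Leary and Petrosyan \cite[\S1]{LP} constructed a virtually torsion-free hyperbolic group $\Gamma$ with $\vcd\Gamma=2$ and $\ucd\Gamma=3$. It turns out that the counterexamples cannot be recognised.

\begin{corollary}
No algorithm decides, given a finite presentation of a virtually torsion-free hyperbolic group $G$, whether $\vcd G=\ucd G$.
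\end{corollary}

\begin{proof}
Take $G=G_w*\Gamma$, with $G_w$ as above for $n=3$. Then $\ucd G=3$, while $\vcd G=\cd G_w$.
\end{proof}

\subsection{Dimension over a field}

We begin with some small modules.

\begin{example}
Let $n=3$. Taking $Q$ trivial, we see that every finitely generated abelian group is $\check H^2(\partial G;\Z)$ for some torsion-free hyperbolic group $G$ with $\cd G\leqslant3$. Taking $Q=\langle x\rangle\cong\Z$ and $M=\Z Q/(x-p)\cong\Z[1/p]$, we get $\cd_{\F_p}G=2$ and $\cd_\Q G=3$.
\end{example}

To invert infinitely many primes we use Higman's embedding theorem.

\begin{lemma}\label{lem:module}
Let $\Omega$ be a recursively enumerable set of primes. There is a finitely presented group $Q$ and a finitely presented $\Z Q$--module $M$ such that, for $p\in\Pi$, we have $M\otimes\F_p=0$ if and only if $p\in\Omega$.
\end{lemma}

\begin{proof}
Let $R=\Z[1/p\mid p\in\Omega]$. Let $\Gamma=\mathrm{GL}_2(R)$ act on the right on $R^2$, with standard basis $e_1,e_2$, and let $H$ be the stabiliser of $e_1$. The multiplication tables give recursively enumerable presentations of $\Gamma$ and $H$. By \cite[Theorem~IV.3.1]{LS}, the group $H$ embeds effectively in a $2$--generator recursively presented group $H'$. Put $Q_0=\Gamma*_HH'$. It has a recursively enumerable presentation, so by the same theorem and Higman's theorem \cite[Theorem~IV.7.1]{LS} it embeds in a finitely presented group $Q$.

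Choose $a,b\in\Gamma$ with $e_1a=e_2$ and $e_1b=e_1+e_2$. Let $M_0$ be the $\Z Q_0$--module with one generator $x$, the relations $xh=x$ for the two generators $h$ of $H'$, and the relation $x+xa=xb$. Then $M=M_0\otimes_{\Z Q_0}\Z Q$ is finitely presented. As an abelian group it is a direct sum of copies of $M_0$, so it suffices to consider $M_0$.

For $g\in\Gamma$ the element $xg$ depends only on the vector $e_1g$, and we denote it by $[e_1g]$. The $\Gamma$--translates of the last relation say that $[f]+[f']=[f+f']$ for every basis $f,f'$ of $R^2$. Let $p\in\Omega$. Using the bases $e_2+ke_1/p,\ e_1/p$ for $0\leqslant k<p$, we get
\[[e_2]+[e_1]=[e_2+e_1]=[e_2]+p\,[e_1/p].\]
So $x\in pM_0$, and $M_0\otimes\F_p=0$.

Now let $p\in\Pi\smallsetminus\Omega$, so that $\F_p$ is an $R$--algebra. Consider the Bass--Serre tree of $Q_0$, with vertices $H'g$ and $\Gamma g$. After choosing $g$, the neighbours of $\Gamma g$ are identified with the vectors in $e_1\Gamma$. A function $H'\backslash Q_0\to\F_p$ defines an additive map $M_0\to\F_p$ provided that, around every vertex $\Gamma g$, it is the restriction of an $R$--linear map $R^2\to\F_p$. Every vector in $e_1\Gamma$ belongs to a basis, so a linear map can take any prescribed value on it. We can therefore assign the value $1$ to the vertex $H'$ and extend outwards through the tree. Hence $M_0\otimes\F_p\neq0$.
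\end{proof}

\begin{lemma}\label{lem:necessary}
Let $G$ have a finite classifying space and let $k\geqslant0$. The set $\{p\in\Pi\mid\cd_{\F_p}G\leqslant k\}$ is recursively enumerable, and it is cofinite if it contains $0$.
\end{lemma}

\begin{proof}
Let $\partial$ be the matrix over $\Z G$ of the cellular boundary map from degree $k+1$ to degree $k$. We have $\cd_RG\leqslant k$ if and only if the cokernel of $\partial$ over $RG$ is projective. This holds if and only if $\partial\eta\partial=\partial$ for some matrix $\eta$ over $RG$. Since $G$ is finitely presented, we can enumerate the true equations of this form over all the rings $\F_pG$. A solution over $\Q G$ has finitely many denominators, so it gives a solution over $\F_pG$ for almost all $p$.
\end{proof}

\begin{theorem}\label{thm:fields}
Let $n\geqslant3$ and $\Omega\subseteq\Pi$. There is a torsion-free hyperbolic group $G$ with
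\[\cd_{\F_p}G=\begin{cases}n-1&\text{if }p\in\Omega,\\ n&\text{if }p\in\Pi\smallsetminus\Omega\end{cases}\]
if and only if $\Omega$ is recursively enumerable and is cofinite in case it contains $0$.
\end{theorem}

\begin{proof}
The condition is necessary by Lemma~\ref{lem:necessary}. Conversely, if $0\in\Omega$, apply Theorem~\ref{thm:main} to the trivial group and the finite module $\bigoplus_{p\notin\Omega}\Z/p$. If $0\notin\Omega$, apply it to the module of Lemma~\ref{lem:module}.
\end{proof}

When $n=3$ and $\Omega$ is the set of all primes, we obtain a hyperbolic group of dimension three over $\Q$ and dimension two over every finite field. Products give all other patterns.

\begin{corollary}
Let $d\colon\Pi\to\Z$ be bounded. There is a group $G$ with a finite classifying space such that $\cd_{\F_p}G-d(p)$ is constant if and only if all sublevel sets of $d$ are recursively enumerable and $d(p)\leqslant d(0)$ for almost all $p$.
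\end{corollary}

\begin{proof}
Necessity is Lemma~\ref{lem:necessary}. Conversely, for each $k$ with $\min d\leqslant k<\max d$, apply Theorem~\ref{thm:fields} with $n=3$ and $\Omega=\{p\mid d(p)\leqslant k\}$. Let $G$ be the product of the resulting groups. By \eqref{eq:cd} and the K\"unneth formula, their dimensions over a field add up.
\end{proof}

\subsection{Questions}

Our proof of Theorem~\ref{thm:qi} needs cells of dimension three.

\begin{ques}
Is quasi-isometry decidable for hyperbolic groups of cohomological dimension two?
\end{ques}

In the setting of \cite{PP}, the Bredon dimension is computable from the underlying poset. We do not know whether the virtual dimension is computable there.

\begin{ques}
Is there an algorithm that computes $\vcd G$, when $G$ is virtually torsion-free and is given as the fundamental group of a non-positively curved simple complex of finite groups?
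\end{ques}

\end{document}
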